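# The Degrees-of-Freedom Region of Single-Hop MIMO Networks, With and Without Secrecy

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the degrees-of-freedom (DoF) region of every single-hop Gaussian network with unicast messages, generic complex channels and global channel knowledge. The numbers of users, the number of antennas at each node and the connectivity are arbitrary. So is the set of receivers from which unintended messages must be kept secret. The region is a rational polytope, computable from the antenna numbers and the connectivity.

For these networks, the result proves Jafar's conjectures on spatial scale invariance, duality, diversity and linearity. It shows that the Cadambe–Jafar outer bound is the DoF region of the single-antenna X network. It also shows that the $M\times K$ X network with confidential messages has exactly $K(M-1)/(K+M-2)$ secure DoF.

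## 1. Introduction

Interference alignment has determined the high-SNR capacity of many particular networks, usually with a separate scheme and converse for each. To our knowledge, the best previous results are the following.

- **Single-antenna X networks.** Cadambe and Jafar [2] found the sum DoF and an outer bound on the region. Wang [3] showed that the bound is tight for two receivers and left the general case open.
- **MIMO networks.** The region is known for two transmitters and two receivers [4, 5]. For larger networks, exact results concern special, mostly symmetric configurations. Examples are the three-user $a\times b$ interference channel [6] and the sum DoF of X networks in which one antenna number divides the other [7]. The "decomposition" lower bound [8] was conjectured to be optimal in most of the range where it exceeds the counting bound [9]. This was proved for certain families of antenna ratios [9, 10].
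- **General principles.** Jafar conjectured that DoF scale with the antenna numbers, are preserved by reversing the network, agree for constant and fading channels, and are achieved linearly over fading channels. See [7, Section 1].
- **Secrecy.** The regions of the single-antenna multiple-access and interference channels are known [11], as are the sum DoF of small MIMO networks such as that of [12]. For the single-antenna $M\times K$ X network with confidential messages, Gou and Jafar [13] and Wang, Xiao, Skoglund and Poor [1] proved
$$\frac{K(M-1)}{K+M-1}\le d_{\rm sum}\le\frac{K(M-1)}{K+M-2}.$$
The upper bound was shown to be tight for $K=2$ [1].

We prove one theorem that covers all these networks.

**Sources of ideas.** The converse applies the Harder–Narasimhan construction to entropies of linear projections. Related subspace arguments appear in [9] and in Brascamp–Lieb theory [15]. Sun [16] recently combined the representation theory of subspaces with alignment for a distributed computation problem. Our scheme draws on Schofield's theory of general quiver representations [14], partial fractions as in cross-subspace alignment [17], monomial constellations [2, 18], and aligned jamming [1, 11].

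## 2. Model and results

There are $M$ transmitters and $K$ receivers. Transmitter $m$ has $a_m$ antennas and receiver $k$ has $b_k$. An arbitrary set of pairs $km$ are *links*, written $m\sim k$, and every node has at least one link. Receiver $k$ observes
$$Y_k(t)=\sum_{m\sim k}H_{km}(t)X_m(t)+Z_k(t).$$
The noise is standard complex Gaussian, and each transmitter has average power at most $P$. All nodes know the channel $H=(H_{km})$. We treat two models.

- **Constant:** $H$ is fixed, and statements hold for Lebesgue-almost every $H$.
- **Fading:** the $H(t)$ are i.i.d., with a bounded density and a finite second moment.

Each link carries an independent uniform message $W_{km}$, possibly of rate zero. A transmitter knows only its own messages and has private randomness. Write $W_k$ for the messages intended for receiver $k$, and $W_{-k}$ for the rest.

An arbitrary set $\mathcal S$ of receivers is *untrusted*. As the block length $n$ grows, we require vanishing error probability and strong secrecy:
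$$\mathsf I(W_{-k};Y_k^n,W_k\mid H^n)\to0\qquad(k\in\mathcal S).$$
An external eavesdropper is an untrusted receiver with zero rates. A helper is a transmitter with zero rates.

The *DoF region* is the closure of the set of limits $d=\lim_{P\to\infty}\mathbf R(P)/\log P$ of achievable rate tuples. Put
$$c_m=\sum_k d_{km},\qquad r_k=\sum_m d_{km}.$$

Call $H$ *generic* if its entries are algebraically independent over $\mathbb Q$. For generic $H$, define the polytope
$$\mathcal P=\operatorname{conv}\Big\{\big((\operatorname{rank}V_m)_m,\ (\operatorname{rank}U_k)_k,\ (\operatorname{rank}U_k^{\mathsf T}H_{km}V_m)_{km}\big)\Big\}.$$
Here $V_m$ and $U_k$ range over complex matrices with $a_m$ and $b_k$ rows. Any two generic channels are related by an automorphism of $\mathbb C$, so $\mathcal P$ does not depend on $H$.

**Theorem 1.** *In both models, the DoF region is the set of $d\ge0$ for which some $(v,u,e)\in\mathcal P$ satisfies*
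$$v_m\ge c_m,\qquad u_k\ge r_k,\qquad e_{km}\le d_{km}$$
*for all nodes and links, and*
$$b_k-u_k\le\sum_{m\sim k}(v_m-c_m)\qquad(k\in\mathcal S).$$
*The converse holds even if secrecy is weakened to $\mathsf I(W_{-k};Y_k^n\mid H^n)=n\,o(\log P)$.*

The polytope $\mathcal P$ involves only one channel use and imposes no decodability condition. The quantity $v_m-c_m$ is the dimension of the artificial noise sent by transmitter $m$.

**Corollary 2 (general principles).**

1. *The region is the same for constant and fading channels. It is computable by a finite integer recursion followed by linear programming.*
2. *Multiplying all antenna numbers by an integer $q$ multiplies the region by $q$.*
3. *If $\mathcal S=\emptyset$, the reciprocal network has the same region.*
4. *If $\mathcal S=\emptyset$, linear beamforming over symbol extensions of the fading channel approaches every point of the region.*

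**Corollary 3 (single antennas).** *With one antenna per node, $d\ge0$ is in the region if and only if there are $j_m\ge0$ such that every link satisfies*
$$r_k+c_m-d_{km}+j_m\le1,\qquad\text{and}\qquad c_m-d_{km}+j_m\le\sum_{m'\sim k}j_{m'}\ \text{ if }k\in\mathcal S.$$
*For $\mathcal S=\emptyset$ this is the outer bound of [2]. For $M\ge2$, the fully connected X network with confidential messages has sum DoF*
$$\frac{K(M-1)}{K+M-2}.$$
*With one or more external eavesdroppers added, its sum DoF is $K(M-1)/(K+M-2+1/M)$.*

Thus both upper bounds of [1] are tight.

**Corollary 4 (closed forms).** *Let the network be fully connected, with $\mathcal S=\emptyset$.*

1. *Take $G$ cells, each with $L$ users having $a$ antennas and a base station having $b$ antennas. If $La^2+b^2\le(G-1)Lab$, the uplink and downlink both have sum DoF $GL\,ab/(La+b)$.*
2. *Take an X network with $a$ antennas per transmitter and $b$ per receiver. If $Ma^2+b^2\le Mab$, its sum DoF is $MK\,ab/(Ma+(K-1)b)$.*

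The hypothesis of part 1 says exactly that the decomposition bound $ab/(La+b)$ is at least the counting bound $(a+b)/(GL+1)$. So the decomposition bound is optimal throughout the range studied in [9, 10]. The case $L=1$ is the interference channel.

**The idea of the scheme.** Suppose there is one antenna per node and we could design the channel. Let transmitter $m$ send a polynomial $f_m(x)$ of degree less than $Tc_m$. Give link $km$ the gain $1/\alpha_{km}(x)$, where $\deg\alpha_{km}=Td_{km}$.

By the Chinese remainder theorem, the residues $f_m\bmod\alpha_{km}$ can carry independent messages. Receiver $k$ reads its messages from the partial fractions of $\sum_m f_m/\alpha_{km}$. All its interference is a single polynomial of degree less than $T\max_m(c_m-d_{km})$. Everything fits into $T$ dimensions exactly when the bound of [2] holds.

Sections 5 and 6 construct the matrix version of this scheme. Section 7 shows that almost every channel can emulate the designed one.

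## 3. The quiver of a network

A *representation* $N$ of a directed graph, or quiver, assigns a vector space $N_y$ to each vertex and a linear map to each arrow. A *subrepresentation* is a family of subspaces preserved by these maps.

Our quiver has a vertex for each transmitter $m$, each receiver $k$ and each link $km$. Its arrows are $km\to m$ and $km\to k$. A generic channel defines a representation $R$ with
$$R_m=R_{km}=\mathbb C^{a_m},\qquad R_k=\mathbb C^{b_k}.$$
The map on $km\to m$ is the identity, and the map on $km\to k$ is $H_{km}$. Let $\mathcal Q$ be the convex hull of the dimension vectors $(v_m,\kappa_{km},i_k)$ of the subrepresentations of $R$.

Matrices $V_m,U_k$ give a subrepresentation
$$A_m=\operatorname{im}V_m,\qquad A_k=\ker U_k^{\mathsf T},\qquad A_{km}=A_m\cap H_{km}^{-1}A_k.$$
The codimension of $A_{km}$ in $A_m$ is $\operatorname{rank}U_k^{\mathsf T}H_{km}V_m$. The spaces $A_{km}$ may be shrunk arbitrarily, and every subrepresentation arises in this way. Hence the condition in Theorem 1 says that some $(v,\kappa,i)\in\mathcal Q$ satisfies
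$$\kappa_{km}=v_m-d_{km},\quad v_m\ge c_m,\quad i_k\le b_k-r_k,\quad i_k\le\sum_{m\sim k}(v_m-c_m)\ \ (k\in\mathcal S).\tag{1}$$

We recall some standard facts. The spaces $\operatorname{Hom}(N,N')$ and $\operatorname{Ext}(N,N')$ are the kernel and cokernel of the map
$$\bigoplus_y\operatorname{Hom}(N_y,N'_y)\to\bigoplus_{y\to y'}\operatorname{Hom}(N_y,N'_{y'}),\qquad \phi\mapsto(\phi_{y'}N_{y\to y'}-N'_{y\to y'}\phi_y).\tag{2}$$
A short exact sequence in either argument gives a six-term exact sequence. The property $\operatorname{Ext}(N,N')=0$ passes to subrepresentations of $N$, quotients of $N'$, extensions in either argument, and restrictions to subquivers. It implies
$$\langle N,N'\rangle:=\sum_y\dim N_y\dim N'_y-\sum_{y\to y'}\dim N_y\dim N'_{y'}\ \ge0.\tag{3}$$

**Lemma 5** (cf. [14]). *If the matrix entries of $N$ are algebraically independent over $\mathbb Q$, then $\operatorname{Ext}(A,N/A)=0$ for every subrepresentation $A$. The same holds for $N=R$.*

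*Proof.* Any assignment of derivatives to the entries extends to a derivation $\partial$ of $\mathbb C$. The map $\phi_y(w)=\partial w\bmod A_y$ is $\mathbb C$-linear on $A_y$. For an arrow with matrix $B$,
$$\phi_{y'}(Bw)-B\phi_y(w)=(\partial B)w\bmod A_{y'}.$$
The matrices $\partial B$ are arbitrary, so (2) is onto. A generic change of basis in each $R_{km}$ makes the entries of $R$ algebraically independent. ∎

## 4. The converse

Take codes with $P\to\infty$, vanishing error probability and normalized rates tending to $d$. All entropies in this section are conditioned on $H^n$.

### 4.1 Normalized entropy

Let $\mathbb F=\mathbb Q(H)$ be the countable field of rational functions in the channel entries. A *signal* $\xi$ is a finite list of $\mathbb F$-linear forms in the inputs, evaluated at each time $t$ using $H(t)$. Let $[\xi]$ be its rounding to Gaussian integers. We use three facts.

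**(a)** If the forms of $\xi$ lie in the span of those of $\eta$, then $\mathsf H([\xi]\mid[\eta])=O(n)$.

Indeed, given $[\eta]$, a rounded combination with coefficients $\phi_j\in\mathbb F$ has $O((1+\sum_j|\phi_j(H(t))|)^2)$ possible values at time $t$. In the fading model, $\mathrm E\log(1+|\phi_j(H)|)$ is finite. This follows from the moment assumption and the standard bound $\Pr(|p(H)|<\epsilon)=O(\epsilon^\delta)$, valid for each nonzero polynomial $p$ and some $\delta>0$.

**(b)** A single form satisfies $\mathsf H([\xi])\le n\log P+O(n)$.

To see this, divide the form by one plus the norm of its coefficient vector, use the power constraint, and rescale as in (a).

**(c)** Let $\bar Y_k$ be the noiseless output. Replacing $Y_k^n$ by $[\bar Y_k]$ changes its mutual information with any messages, given any others, by $O(n)$.

Indeed, $\mathsf H([\bar Y_k]\mid Y_k^n)=O(n)$. In the other direction, $Y_k^n-[\bar Y_k]$ is a bounded signal plus Gaussian noise, so it conveys $O(n)$ information.

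Pass to a subsequence along which
$$h(\xi\mid W')=\lim\frac{\mathsf H([\xi]\mid W')}{n\log P}$$
exists for every signal $\xi$ and every set of messages $W'$. By (a), it depends only on the span of $\xi$. Define conditioning on signals by the chain rule.

Put
$$v_m=h(X_m),\qquad\kappa_{km}=h(X_m\mid W_{km}),\qquad i_k=h(\bar Y_k\mid W_k).$$
Let $W$ denote all the messages. By Fano's inequality and data processing, $X_m$ determines the messages of transmitter $m$ up to negligible entropy. So does $[X_m]$: by (a) and (c), these messages can be recovered from all the rounded inputs, and the other transmitters' inputs are independent of $X_m$ and its messages. Therefore
$$\kappa_{km}=v_m-d_{km},\qquad h(X_m\mid W)=v_m-c_m\ge0.$$
Similarly, $i_k=h(\bar Y_k)-r_k\le b_k-r_k$.

For $k\in\mathcal S$, weak secrecy and Fano's inequality give $\mathsf I(W_{-k};Y_k^n\mid W_k)=n\,o(\log P)$. Hence
$$i_k=h(\bar Y_k\mid W)\le\sum_{m\sim k}h(X_m\mid W)=\sum_{m\sim k}(v_m-c_m).$$
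Thus (1) holds. It remains to show that $(v,\kappa,i)\in\mathcal Q$.

### 4.2 Extracting subrepresentations

Regard $R$ as a representation over $\mathbb F$. Attach to each vertex $y$ a signal $\xi_y$ and a set of messages $W^y$:
$$(\xi_m,W^m)=(X_m,\emptyset),\quad(\xi_{km},W^{km})=(X_m,W_{km}),\quad(\xi_k,W^k)=(\bar Y_k,W_k).$$
For a subspace $S\subseteq R_y$, let $\xi_y/S$ be the signal formed by applying the functionals that vanish on $S$. Define
$$\omega_y(S)=h(\xi_y\mid\xi_y/S,\,W^y).$$
Then $0\le\omega_y(S)\le\min(\dim S,\omega_y(R_y))$, and $(\omega_y(R_y))_y=(v,\kappa,i)$.

**Lemma 6.** *For an arrow $y\to y'$ with map $B$, and subspaces $S\subseteq R_y$ and $S'\subseteq R_{y'}$,*
$$\omega_y(S)+\omega_{y'}(S')\le\omega_y(S\cap B^{-1}S')+\omega_{y'}(S'+BS).$$

*Proof.* Here $y=km$. By the chain rule, the claim is
$$h(BX_m/S'\mid X_m/S,\,W_{km})\le h\big(\xi_{y'}/S'\mid\xi_{y'}/(S'+BS),\,W^{y'}\big).$$
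On the right, condition further on $X_m/S$, on $W_{km}$, and on the inputs and messages of all other transmitters. These determine $\xi_{y'}/(S'+BS)$ and make $\xi_{y'}/S'$ equivalent to $BX_m/S'$. The other transmitters' variables can then be dropped by independence. What remains is the left side. ∎

For $\tau\in[0,1]$, put
$$\psi_y(\tau)=\sup_S\,\big(\omega_y(S)-\tau\dim S\big).$$
This is a maximum of finitely many affine functions, one for each dimension. For all but finitely many $\tau$, each vertex has a unique optimal dimension $n_y(\tau)=-\psi_y'(\tau)$. Every other dimension then falls short of the supremum by at least some $\delta>0$.

Choose $S_y$ within $\delta/2$ of the supremum at each vertex. Suppose $BS_y\not\subseteq S_{y'}$ for some arrow. Replacing this pair as in Lemma 6 changes both dimensions and preserves their sum, and it does not decrease the total objective. But the new pair falls short by at least $2\delta$, while the old pair falls short by at most $\delta$. This is a contradiction.

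So $(S_y)$ is a subrepresentation. Extending scalars to $\mathbb C$ gives $(n_y(\tau))_y\in\mathcal Q$. Finally,
$$\omega_y(R_y)=\psi_y(0)-\psi_y(1)=\int_0^1n_y(\tau)\,d\tau.$$
Convexity gives $(v,\kappa,i)\in\mathcal Q$, which proves the converse.

## 5. A rigid chain of subrepresentations

We turn to achievability. The solutions of (1) form a rational polytope. It therefore suffices to treat a rational $d$ with a rational witness $(\bar v,\bar\kappa,\bar i)\in\mathcal Q$.

**Lemma 7.** *There is a chain of subrepresentations*
$$R=A^0\supseteq A^1\supseteq\dots\supseteq A^T\supseteq A^{T+1}=0$$
*such that $A^1,\dots,A^T$ have mean dimension vector $(\bar v,\bar\kappa,\bar i)$, and the quotients $G^t=A^t/A^{t+1}$ satisfy*
$$\operatorname{Ext}(A^s,G^t)=\operatorname{Ext}(G^s,G^t)=\operatorname{Ext}(G^s,R/A^{t+1})=0\qquad(0\le t<s\le T).$$

*Proof.* Write $|A|$ for the total dimension of $A$. Consider the probability distributions on dimension vectors of subrepresentations that have the prescribed mean. Choose one maximizing $\mathrm E|A|^2$. This is a rational linear program, so we may take all probabilities to be multiples of some $1/T$. List corresponding subrepresentations $A^1,\dots,A^T$ in decreasing order of total dimension.

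Suppose there is a nonzero morphism $A^s\to R/A^t$ with $s\ge t$. Let its kernel be $A'$ and its image be $A''/A^t$. Then
$$\dim A'+\dim A''=\dim A^s+\dim A^t,\qquad |A'|<|A^s|\le|A^t|<|A''|.$$
Moving a little probability from $A^s,A^t$ to $A',A''$ increases the objective, a contradiction. So $\operatorname{Hom}(A^s,R/A^t)=0$ for $s\ge t$. In particular, $A^s\subseteq A^t$.

For $t<s$, consider the exact sequence
$$\operatorname{Hom}(A^s,R/A^t)\to\operatorname{Ext}(A^s,G^t)\to\operatorname{Ext}(A^s,R/A^{t+1}).$$
The first term is zero. The last is zero by Lemma 5, since $A^s\subseteq A^{t+1}$. So the middle term is zero.

Next, $\operatorname{Hom}(A^{s+1},G^t)\subseteq\operatorname{Hom}(A^{s+1},R/A^{t+1})=0$. Hence $\operatorname{Ext}(G^s,G^t)$ embeds in $\operatorname{Ext}(A^s,G^t)=0$. Finally, $R/A^{t+1}$ is an iterated extension of $G^0,\dots,G^t$. ∎

Let $v_m(t),\kappa_{km}(t),i_k(t)$ be the dimensions of $A^t$. For a set $J$ of receivers linked to $m$, put
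$$e_{km}=v_m-\kappa_{km}\ge0,\qquad f_{m,J}=v_m-\sum_{k\in J}e_{km}.$$
For a sequence $f(0),\dots,f(T+1)$ with $f(T+1)=0$, write
$$\Delta f(t)=f(t)-f(t+1),\qquad\hat f(s)=\sum_{t=0}^s t\,\Delta f(t).$$
Call $f$ *persistent* if $f(s)>0$ implies $\Delta f(t)\ge0$ for all $t<s$.

**Lemma 8.**

1. *Each $e_{km}$ is unimodal: if $\Delta e_{km}(s)<0$, then $\Delta e_{km}(t)\le0$ for all $t<s$.*
2. *Each $f_{m,J}$ is persistent.*
3. *Let $J$ be a set of transmitters linked to $k$, and put $g=b_k-i_k-\sum_{m\in J}e_{km}$. Then $t\mapsto g(T+1-t)$ is persistent.*
4. *Let $L$ be a set of transmitters linked to $k$. For $m\in L$, let $F_m=f_{m,J_m}$, where $k\in J_m$. If $\sum_{m\in L}F_m(s)>i_k(s)$, then some $L'\subseteq L$ satisfies $\sum_{m\in L'}\Delta F_m(t)\ge\Delta i_k(t)$ for all $t<s$.*

*Proof.* In each part we restrict to a subquiver and apply Lemma 7 and (3).

(1) Restrict to the arrow $km\to m$. The map $G^s_{km}\to G^s_m$ has a kernel, so $G^s$ contains $N=(\mathbb C\to0)$. Thus $0\le\langle N,G^t\rangle=-\Delta e_{km}(t)$.

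(2) Restrict to the vertex $m$ and the arrows $km\to m$ for $k\in J$. The space $A^s_m\cap\bigcap_{k\in J}A^s_{km}$ has dimension at least $f_{m,J}(s)>0$. A nonzero vector in it spans a subrepresentation $N\subseteq A^s$ of dimension one at every vertex. Thus $0\le\langle N,G^t\rangle=\Delta f_{m,J}(t)$.

(3) Suppose $g(s)>0$. We must show that $g(t+1)\ge g(t)$ for $s\le t\le T$. There is a nonzero functional $\lambda$ on $R_k$ that vanishes on $A^s_k+\sum_{m\in J}H_{km}A^s_m$.

Restrict to the vertex $k$ and the arrows $m\leftarrow km\to k$ for $m\in J$. Let $N$ have $\mathbb C$ at every vertex, with identity maps. The functionals $\lambda$ and $\lambda H_{km}$ define a morphism $R/A^s\to N$. Its image $N'$ satisfies $\operatorname{Ext}(G^t,N')=0$.

The quotient $N/N'$ is a sum of representations $\mathbb C\xrightarrow{1}\mathbb C$ supported on arrows $km\to m$. For such a target, (2) is onto. Hence $\operatorname{Ext}(G^t,N)=0$, and $0\le\langle G^t,N\rangle=g(t+1)-g(t)$.

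(4) By counting dimensions, there are $w_m\in\bigcap_{l\in J_m}A^s_{lm}$, not all zero, with $\sum_{m\in L}H_{km}w_m=0$. Let $L'=\{m:w_m\ne0\}$. Restrict to the arrows $lm\to m$ and $km\to k$, for $m\in L'$ and $l\in J_m$.

The $w_m$ generate a subrepresentation $N\subseteq A^s$ with $\dim N_k\le|L'|-1$ and dimension one elsewhere. Thus
$$0\le\langle N,G^t\rangle\le\sum_{m\in L'}\Delta F_m(t)-\Delta i_k(t).\qquad∎$$

We record three consequences. Summation by parts gives
$$\hat f(T)-\hat f(s)=s\,f(s+1)+\sum_{t>s}f(t).\tag{4}$$
In particular, $\hat f(T)=\sum_{t=1}^Tf(t)$, so $\hat e_{km}(T)=Td_{km}$.

If $e$ is unimodal, then $\hat e$ first decreases and then increases, both weakly. Hence
$$\hat e(s')\le\max(\hat e(s),\hat e(s''))\qquad(s\le s'\le s'').\tag{5}$$
Since $\hat e(0)=0$, the sequence $\hat e$ is nondecreasing once it is positive.

If $f$ is persistent, then
$$\hat f(s')\ge\min(\hat f(s),\hat f(T))\qquad(s\le s').\tag{6}$$
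Indeed, if $f(t)>0$ for some $t>s'$, then $\hat f$ is nondecreasing on $[0,s']$. Otherwise (4) gives $\hat f(s')\ge\hat f(T)$.

## 6. A network of polynomials

### 6.1 Hall's theorem for polynomial matrices

Let $\Pi_\ell$ be the space of polynomials in $x$ of degree less than $\ell$.

**Lemma 9.** *Consider a bipartite graph of rows $\rho$ and columns $\gamma$, each with a nonnegative integer level $\ell$. Assume that $\ell(\gamma)\le\ell(\rho)$ on every edge. Assume also that every set of rows has total level at most that of its neighbourhood.*

*Then some matrix over $\mathbb Q[x]$, supported on the edges and with entries of degree at most $\ell(\rho)-\ell(\gamma)$, maps $\bigoplus_\gamma\Pi_{\ell(\gamma)}$ onto $\bigoplus_\rho\Pi_{\ell(\rho)}$.*

*Proof.* Hall's theorem gives nonnegative integer edge weights $n_{\rho\gamma}$ that sum to $\ell(\rho)$ at each row and to at most $\ell(\gamma)$ at each column. By shifting weight alternately around cycles, we may assume that their support is a forest.

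We choose a set $J_y\subset\mathbb Q$ of size $\ell(y)$ for each vertex, and a set $S_{\rho\gamma}$ of size $n_{\rho\gamma}$ for each forest edge. We require that
$$S_{\rho\gamma}\subseteq J_\gamma\subseteq J_\rho,$$
and that edges sharing a vertex have disjoint sets.

To do this, root each tree and work outward. For a child column, choose a set of the required size between the edge's set and the parent's set. For a child row, choose a superset of the parent's set. Then place the sets of the child's remaining edges disjointly in the unused part of its set.

Put $\pi_y=\prod_{a\in J_y}(x-a)$. Identify $\Pi_{\ell(y)}$ with $\mathbb Q^{J_y}$ through the residues of $f/\pi_y$. Give each forest edge the entry $\lambda_{\rho\gamma}\pi_\rho/\pi_\gamma$, and set all other entries to zero.

The map now splits into one block for each point $a$. That block is the scalar matrix $(\lambda_{\rho\gamma})$, restricted to the vertices whose sets contain $a$. The edges with $a\in S_{\rho\gamma}$ form a matching that covers all its rows. So for $\lambda$ outside a proper algebraic set, every block is onto. ∎

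The *surplus* of a set of rows is the total level of its neighbourhood minus its own total level.

### 6.2 The construction

Choose a basis of each $R_y$ adapted to the chain of Lemma 7. The *level* of a basis vector is the largest $t$ such that it lies in $A^t_y$. Thus $\hat v_m(s)$ is the sum of those levels at vertex $m$ that are at most $s$. The same holds for $\hat\kappa_{km}$ and $\hat i_k$.

Call a polynomial matrix between two such bases *admissible* if each entry has degree at most its row level minus its column level. The entry must be zero if this difference is negative. The maps of $R$ are admissible constant matrices.

Let $\alpha_{km}(x)$ and $\beta_{km}(x)$ be admissible matrices for the arrows $km\to m$ and $km\to k$, with all allowed coefficients taken to be independent indeterminates $z$. Let $p=x^T+p_{T-1}x^{T-1}+\dots+p_0$ have further indeterminate coefficients. Put
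$$\mathbb O=\mathbb Z[z,p_0,\dots,p_{T-1}],\qquad\mathbb E=\operatorname{Frac}\mathbb O,\qquad\mathbb L=\mathbb E[x]/(p).$$
Eliminating $p_0$ gives
$$\mathbb O[x]/(p)=\mathbb Z[\theta],\qquad\theta=(z,p_1,\dots,p_{T-1},x).\tag{7}$$
So $\mathbb L$ has degree $T$ over $\mathbb E$, and it is also the field of rational functions in the *free* variables $\theta$.

The matrix $\alpha_{km}$ is invertible over $\mathbb L$, because it specializes to the invertible map of $R$. Define the designed channel by
$$\mathbf H_{km}=\beta_{km}\alpha_{km}^{-1}.$$
Let $\mathcal V_m,\mathcal K_{km}\subseteq\mathbb L^{a_m}$ and $\mathcal I_k\subseteq\mathbb L^{b_k}$ be the $\mathbb E$-subspaces $\bigoplus\Pi_\ell$ given by the levels at the corresponding vertices. Admissibility gives
$$\alpha_{km}\mathcal K_{km}\subseteq\mathcal V_m,\qquad\mathbf H_{km}\alpha_{km}\mathcal K_{km}\subseteq\mathcal I_k.$$
Put
$$\mathcal M_{km}=\mathcal V_m/\alpha_{km}\mathcal K_{km},\qquad\mathcal J_m=\bigcap_{k\sim m}\alpha_{km}\mathcal K_{km}.$$
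Then $\dim_{\mathbb E}\mathcal M_{km}=Td_{km}$ and $\dim_{\mathbb E}\mathcal I_k=T\bar i_k$.

**Proposition 10.**

- **(T)** *For each $m$, the map $\mathcal V_m\to\bigoplus_k\mathcal M_{km}$ is onto.*
- **(R)** *For each $k$, the map $\bigoplus_m\mathcal M_{km}\to\mathbb L^{b_k}/\mathcal I_k$ induced by the $\mathbf H_{km}$ is injective.*
- **(S)** *For each $k\in\mathcal S$, we have $\sum_{m\sim k}\mathbf H_{km}\mathcal J_m=\mathcal I_k$.*

*Proof.* We reduce each claim to the surjectivity of a polynomial matrix. Surjectivity is the nonvanishing of a minor, so one specialization of the indeterminates suffices. Lemma 9 supplies one if every surplus is nonnegative.

**(T)** We need the map $(f,(w_k))\mapsto(f-\alpha_{km}w_k)_k$ to be onto $\bigoplus_k\mathcal V_m$.

We may replace $f$ in the $k$th component by $\phi_kf$, with $\phi_k$ a general admissible square matrix. Indeed, these matrices form a finite-dimensional algebra with identity. A general $\phi_k$ is therefore a unit, and $\phi_k^{-1}\alpha_{km}$ is admissible. After this replacement, all allowed entries are independent, as in Lemma 9.

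Given a set of rows, let $s_k$ be its highest level in the $k$th copy of $\mathcal V_m$, or $0$ if it has no row there. Let $s=\max_ks_k$ and $J=\{k:\hat e_{km}(s_k)>0\}$. By (5) and (6), the surplus is at least
$$\hat v_m(s)-\sum_k\hat e_{km}(s_k)\ \ge\ \hat f_{m,J}(s)\ \ge\ \min(0,\hat f_{m,J}(T)).$$
The last expression is zero, since $\hat f_{m,J}(T)\ge T(\bar v_m-c_m)\ge0$.

**(R)** Pair $f,g\in\mathbb L$ by taking the coefficient of $x^{T-1}$ in $fg\bmod p$. This pairing is nondegenerate, and $\Pi_\ell^\perp=\Pi_{T-\ell}$. Extend it coordinatewise. We claim that the map
$$\mathcal I_k^\perp\oplus\bigoplus_m\mathcal V_m^\perp\to\bigoplus_m\mathcal K_{km}^\perp,\qquad(\eta,(\zeta_m))\mapsto(\beta_{km}^{\mathsf T}\eta-\alpha_{km}^{\mathsf T}\zeta_m)_m\tag{8}$$
is onto.

This implies (R). Suppose $f_m\in\mathcal V_m$ and $\sum_m\mathbf H_{km}f_m\in\mathcal I_k$. Then $(\alpha_{km}^{-1}f_m)_m$ is orthogonal to the image of (8). So each $f_m$ lies in $\alpha_{km}\mathcal K_{km}$.

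The map (8) has the form in Lemma 9, with each level $\ell$ replaced by $T-\ell$. Put $u^*(t)=b_k-i_k(T+1-t)$ and $e_m^*(t)=e_{km}(T+1-t)$. A set of rows with highest levels $s_m$ has surplus at least
$$\widehat{u^*}(\max_ms_m)-\sum_m\widehat{e_m^*}(s_m).$$
Each $e_m^*$ is unimodal. By Lemma 8(3), each $u^*-\sum_{m\in J}e_m^*$ is persistent. Its sum over $1\le t\le T$ is at least $T(b_k-\bar i_k-r_k)\ge0$. The argument for (T) now applies unchanged.

**(S)** It suffices to show that
$$(f_m,w_{lm})_{m\sim k,\ l\sim m}\mapsto\Big((f_m-\alpha_{lm}w_{lm})_{l,m},\ \sum_m\beta_{km}w_{km}\Big)$$
is onto $\bigoplus_{l,m}\mathcal V_m\oplus\mathcal I_k$. Insert matrices $\phi_{lm}$ as in (T).

Given a set of rows, let $s$ be its highest level in $\mathcal I_k$ and $s_{lm}$ its highest level in copy $(l,m)$. Put $s_m=\max_ls_{lm}$. The surplus is at least $\sum_m\sigma_m-\hat i_k(s)$, where
$$\sigma_m=\hat v_m(s_m)-\sum_{l\ne k}\hat e_{lm}(s_{lm})+\hat\kappa_{km}(\max(s,s_{km}))-\hat v_m(s_{km}).$$
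If $s_{km}<s$, raising $s_{km}$ to $s$ changes $\sigma_m$ by $\hat v_m(s_{km})-\hat v_m(\min(s,s_m))\le0$. So we may assume $s\le s_{km}\le s_m$.

Fix $m$. Let $J=\{l\ne k:\hat e_{lm}(s_{lm})>0\}$ and $F_m=f_{m,J\cup\{k\}}$. By (5),
$$\sigma_m\ge\hat f_{m,J}(s_m)-\max\big(\hat e_{km}(s_m),\hat e_{km}(s)\big).$$
If the first term attains the maximum, apply (6) to $F_m$. If the second does, apply (6) to $f_{m,J}$ and use $\hat e_{km}(s)\le\hat e_{km}(T)$. In both cases,
$$\sigma_m\ge\min\big(\hat F_m(s),\hat F_m(T)\big).$$
Note also that $\hat F_m(T)\ge T(\bar v_m-c_m)\ge0$.

Let $L=\{m:\hat F_m(s)<\hat F_m(T)\}$ and $\Phi=\sum_{m\in L}F_m-i_k$. The surplus is at least
$$\hat\Phi(s)+\sum_{m\notin L}\hat F_m(T).$$
There are two cases.

- Suppose $\Phi(t)\le0$ for all $t>s$. Then $\hat\Phi(s)\ge\hat\Phi(T)$ by (4). The surplus is at least $T\big(\sum_{m\sim k}(\bar v_m-c_m)-\bar i_k\big)$, which is nonnegative by (1).
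- Suppose $\Phi(t)>0$ for some $t>s$. For each $m\in L$, equation (4) shows that $F_m$ is positive somewhere above $s$, so $\Delta F_m\ge0$ on $[0,s]$. Together with Lemma 8(4), this gives $\Delta\Phi\ge0$ on $[0,s]$. Hence $\hat\Phi(s)\ge0$, and the surplus is nonnegative. ∎

By (T), lift each summand $\mathcal M_{km}$ to a subspace $\mathcal D_{km}\subseteq\mathcal V_m$ of dimension $Td_{km}$. Transmitter $m$ will send its message for $k$ in $\mathcal D_{km}$ and artificial noise in $\mathcal J_m$.

At receiver $k$, all unintended signals lie in $\mathcal I_k$. By (R), the intended signals are decodable. By (S), the noise fills $\mathcal I_k$ whenever $k$ is untrusted.

## 7. Emulation on the Gaussian channel

### 7.1 Almost every channel has the designed form

**Lemma 11.** *Let $\mathcal N$ be a null set of complex values of $\theta$. For almost every $H$, one can choose measurably a point $\theta\notin\mathcal N$ and invertible matrices $g_m,g_k$ such that*
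$$H_{km}=g_k\,\mathbf H_{km}(\theta)\,g_m^{-1}\quad\text{on every link}.\tag{9}$$
*If $H$ has a density, the choice can be randomized so that $\theta$ has a density.*

*Proof.* The right side of (9) is a rational map of $(\theta,g)$ defined over $\mathbb Q$. Its image contains the generic channel defining $R$: take the adapted bases for $g$, and the maps of $R$ for $\alpha$ and $\beta$. So the map is dominant. It is therefore a submersion on a Zariski-open set whose image has full measure.

Cover that set by countably many product charts $\Omega\times\Omega'$ in which the map is projection onto $\Omega$. By Fubini's theorem, for almost every point of $\Omega'$ the corresponding section avoids $\mathcal N$ almost everywhere on $\Omega$. Patch these sections together. For the last assertion, choose the point of $\Omega'$ at random with a density. ∎

We use Kleinbock's theorem [19, Theorem 1.1] in the following weaker form. Let $f_1=1,f_2,\dots,f_D$ be polynomials that are linearly independent over $\mathbb R$. For almost every complex $\theta$, there is $c(\theta)>0$ such that
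$$\Big|\sum_jn_jf_j(\theta)\Big|\ge c(\theta)\,\|\mathbf n\|_\infty^{-D/2}\qquad\text{for all }\mathbf n\in\mathbb Z^D\setminus\{0\}.\tag{10}$$

### 7.2 Modulation

Choose $\mathbb E$-bases of all the $\mathcal D_{km}$ and $\mathcal J_m$. Clear denominators so that these vectors, and their images under the $\mathbf H_{lm}$, have entries in $\mathbb Z[\theta]$.

Let $\mathcal C(q,Q)\subset\mathbb O$ consist of the polynomials of total degree at most $q$ with coefficients in $[-Q,Q]$. Let $\mu(q)$ be the number of monomials of degree at most $q$. Then $\mu(q+q_0)/\mu(q)\to1$ as $q\to\infty$, for every fixed $q_0$.

In each channel use, transmitter $m$ multiplies each of its basis vectors by a symbol from $\mathcal C(q,Q)$ and forms the sum $\mathbf x_m$. The symbols on $\mathcal J_m$ are fresh, independent and uniform. Write $\mathbf u_{km}$ for the symbols on $\mathcal D_{km}$, and put
$$\mathbf y_k=\sum_{m\sim k}\mathbf H_{km}\mathbf x_m.$$
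Expand each entry of $\mathbf y_k$ in $1,x,\dots,x^{T-1}$. The coefficients lie in $\mathcal C(q+q_0,CQ)$, for integers $q_0,C$ that do not depend on $q$ or $Q$. The same holds for the unintended part of $\mathbf y_k$.

By (7), each entry is thus an integer combination of
$$D=T\mu(q+q_0)$$
fixed, linearly independent polynomials in $\theta$. Choose $(\theta,g)$ by Lemma 11 so that (10) holds for these polynomials. Set $Q=\lfloor P^{1/(D+4)}\rfloor$ and send
$$X_m=Q^{(D+1)/2}\,g_m\,\mathbf x_m(\theta).$$
The peak power is at most $C'(H)Q^{D+3}=o(P)$. In any channel state where this bound exceeds $P$, all transmitters stay silent.

Otherwise, receiver $k$ computes
$$g_k^{-1}Y_k=Q^{(D+1)/2}\,\mathbf y_k(\theta)+g_k^{-1}Z_k.$$
By (10), distinct values of $\mathbf y_k$ give points at distance at least $c'(H)Q^{1/2}$ from each other. So the receiver recovers $\mathbf y_k$, and by (R) its own symbols, outside a *bad event*. This event depends only on the current channel state and noise. Its probability tends to zero as $P\to\infty$, in both channel models.

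### 7.3 Leakage

Put
$$\lambda=\log|\mathcal C(q,Q)|,\qquad\lambda'=\log|\mathcal C(q+q_0,CQ)|.$$
Letting first $P\to\infty$ and then $q\to\infty$, we have
$$T\lambda/\log P\to1,\qquad T\lambda'/\log P\to1.\tag{11}$$

Let all symbols be independent and uniform, and fix $k\in\mathcal S$. Write $\mathbf u_k$ for the message symbols intended for $k$, and $\mathbf u_{-k}$ for the other message symbols.

The unintended part of $\mathbf y_k$ lies in the coordinate subspace $\mathcal I_k$. Hence $\mathsf H(\mathbf y_k\mid\mathbf u_k)\le T\bar i_k\lambda'$. By (S), some $T\bar i_k$ noise vectors have linearly independent images at receiver $k$. Hence $\mathsf H(\mathbf y_k\mid\mathbf u_k,\mathbf u_{-k})\ge T\bar i_k\lambda$. Therefore
$$\mathsf I(\mathbf u_{-k};\mathbf y_k\mid\mathbf u_k)\le\Lambda:=T(\lambda'-\lambda)\max_lb_l.\tag{12}$$

### 7.4 The outer code

Fix a small $\delta>0$, and take $P$ so large that the bad event has probability below $\delta/2$.

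For each link with $d_{km}>0$, the alphabet $\mathcal U$ of $\mathbf u_{km}$ satisfies $\log|\mathcal U|=Td_{km}\lambda$. Draw an i.i.d. uniform codebook over $\mathcal U$ of rate $(1-2\delta)\log|\mathcal U|-2$. Split it into bins of rate $\Lambda+1$. The message selects a bin, and the transmitter sends a uniformly chosen codeword from that bin.

*Reliability.* With probability tending to one, at most $\delta n$ channel uses are bad. An independent codeword lies within Hamming distance $2\delta n$ of the transmitted one with probability at most $2^n|\mathcal U|^{-(1-2\delta)n}$. By the union bound, minimum-distance decoding succeeds with probability tending to one.

*Secrecy.* We use the standard wiretap coding lemma [20]. For a finite memoryless channel $U\to O$ and an i.i.d. codebook with bin rate greater than $\mathsf I(U;O)$, the expected value of $\mathsf I(\text{message};O^n)$ tends to zero.

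Fix $k\in\mathcal S$ and a message $W_{lm}$ with $l\ne k$. Let $O$ be $\mathbf y_k$ minus the contributions of all the other messages. Then $\mathbf u_{lm}\to O$ is a finite memoryless channel, and $\mathsf I(\mathbf u_{lm};O)\le\Lambda$ by (12).

Given $H^n$, the output $Y_k^n$ is a degraded version of $\mathbf y_k^n$. Revealing the other codewords therefore gives
$$\mathsf I(W_{lm};Y_k^n,\text{ all other messages}\mid H^n)\le\mathsf I(W_{lm};O^n).$$
The right side tends to zero in expectation over the codebooks. Summing over the messages in $W_{-k}$ and using the chain rule gives strong secrecy. So some sequence of codebooks is both reliable and secret.

The rate of $W_{km}$ is $(1-2\delta)Td_{km}\lambda-\Lambda-3$. By (11), its ratio to $\log P$ approaches $d_{km}$ as $P\to\infty$, then $q\to\infty$ and $\delta\to0$. Only countably many rational points and values of $q$ are needed, so one null set of constant channels covers them all. This completes the proof of Theorem 1. ∎

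## 8. Proofs of the corollaries

### Corollary 2

We use Schofield's theorem [14, Theorems 3.3 and 5.4]. For dimension vectors $\mathbf a$ and $\mathbf b$, the following are equivalent:

- the general representation of dimension $\mathbf a+\mathbf b$ has a subrepresentation of dimension $\mathbf a$;
- every representation of dimension $\mathbf a+\mathbf b$ has one;
- $\operatorname{Ext}(N,N')=0$ for some $N,N'$ of dimensions $\mathbf a,\mathbf b$;
- $\langle\mathbf a',\mathbf b\rangle\ge0$ whenever the general representation of dimension $\mathbf a$ has a subrepresentation of dimension $\mathbf a'$.

(1) The formula in Theorem 1 is the same in both models. The last condition above is a recursion that lists the dimension vectors generating $\mathcal Q$.

(2) Let $\mathcal Q_q$ be the polytope of the scaled network. Lemma 5 gives $\operatorname{Ext}(A^{\oplus q},(R/A)^{\oplus q})=0$ for every subrepresentation $A$. Hence $q\mathcal Q\subseteq\mathcal Q_q$.

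Conversely, each dimension vector generating $\mathcal Q_q$ occurs in $R^{\oplus q}$. Filtering by the summands writes it as a sum of $q$ dimension vectors of subrepresentations of $R$. Thus $\mathcal Q_q=q\mathcal Q$, and (1) is homogeneous.

(3) Transposing the channel exchanges $U$ and $V$ in the definition of $\mathcal P$.

(4) In Section 7.2, omit the artificial noise and let the symbols be polynomials of degree at most $q$ with complex coefficients. Keep them fixed for $D$ channel uses. At time $t$, send a suitably scaled $g_m(t)\mathbf x_m(\theta(t))$.

By Lemma 11, the $\theta(t)$ can be taken independent, each with a density. The evaluation matrix of $D$ linearly independent polynomials at $D$ such points is almost surely invertible. So each receiver recovers $\mathbf y_k$ by interpolation, and then its own symbols by (R). All these operations are linear. The scheme delivers $Td_{km}\mu(q)/D\to d_{km}$ interference-free streams per channel use. ∎

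### Corollary 3

The dimension vectors of subrepresentations are the $0/1$ vectors with $\kappa_{km}\le\min(v_m,i_k)$. Thresholding at a uniform random level shows that $\mathcal Q$ is defined by the same inequalities in the unit cube. Substituting $v_m=c_m+j_m$ and $i_k=\max_{m\sim k}(v_m-d_{km})$ into (1) gives the stated region.

For the sum DoF, symmetry and convexity let us take $d_{km}=d$ and $j_m=j$. The constraints become
$$(M+K-1)d+j\le1,\qquad(K-1)d\le(M-1)j.$$
External eavesdroppers strengthen the second constraint to $Kd\le(M-1)j$. Maximizing $MKd$ gives the two values. ∎

### Corollary 4

Consider a bipartite quiver with $n_1$ sources of dimension $a$, $n_2$ sinks of dimension $b$, and $n_3$ arrows. Assume that its automorphism group is transitive on sources and on sinks. For a subrepresentation of the generic representation, let $\xi a$ and $\eta b$ be the mean source and sink dimensions. We claim that
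$$n_1a^2+n_2b^2\le n_3ab\quad\Longrightarrow\quad\xi\le\eta.\tag{13}$$

The sum of two subrepresentations maximizing $\xi-\eta$ is again a maximizer. So there is a largest maximizer, and its dimension vector is invariant under the automorphisms. Applying Lemma 5 and (3) to it gives
$$n_1a^2\xi(1-\xi)+n_2b^2\eta(1-\eta)\ge n_3ab\,\xi(1-\eta).$$
If $\xi>\eta$, then both $\xi(1-\xi)$ and $\eta(1-\eta)$ are smaller than $\xi(1-\eta)$, a contradiction. This proves (13).

Below, $d$ denotes the mean DoF per message.

(1) By Corollary 2(3), it suffices to treat the uplink. Links between cells have rate zero, so $\kappa_{km}=v_m$ on them. This equality then holds for every subrepresentation in the convex combination.

Apply (13) to the quiver of links between cells, where $(n_1,n_2,n_3)=(GL,\,G,\,GL(G-1))$. With (1), it gives $d/a\le(b-Ld)/b$, that is, $d\le ab/(La+b)$.

To attain this value, give weight $d/a$ to the subrepresentation that is zero on links within cells and full elsewhere. Give the remaining weight to $0$.

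(2) Apply (13) to the $M$ arrows entering each receiver, and average over the receivers. With (1), this gives $(K-1)d/a\le(b-Md)/b$, that is, $d\le ab/(Ma+(K-1)b)$.

To attain this value, give weight $(K-1)d/a$ to $R$. Give weight $d/a$ to the subrepresentation that is full at the transmitters and zero elsewhere. These weights sum to at most one because $b\le Ma$. Give the remaining weight to $0$. ∎

## 9. Scope

The theorem assumes generic complex channels, exact channel knowledge and unicast messages. It does not cover multicast, relays, feedback or cooperation between transmitters, and Corollary 2 makes no claim about those settings. The scheme is asymptotic, and we do not bound the gap to capacity at finite SNR.
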